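\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\one}{\mathbf 1}

\title{Renormalization of Gaussian Multiplicative Chaos\\ across the $c=1$ Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The KPZ relation attaches an area measure to Liouville quantum gravity for central charges $c\le 1$, the last one being critical Gaussian multiplicative chaos. For $c>1$ its exponents are complex and surfaces are expected to collapse to branched polymers. We determine the continuum limit of the area as this barrier is crossed.

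We stop a log-correlated field on $\R^d$ at the scale where the local quantum size reaches $e^{-L}$, and count the resulting cells. The background charge $Q$ tends to $\sqrt{2d}$ from below as $L\to\infty$, which in the plane means $c\downarrow1$. There are exactly three regimes, according to the limit $b$ of $L-\pi/\sqrt{2d-Q^2}$. If $b=-\infty$, the renormalized count converges to the derivative chaos $M'$. If $b=+\infty$, it is infinite. If $b$ is finite, it converges to a purely atomic measure directed by $M'$, which is not stable and whose atom sizes are given explicitly by the Landau density. Its small atoms have the statistics of $c=1$ surfaces and its large atoms those of branched polymers. The same measure describes surfaces with wormholes. The compensated atomic measure proposed by Duplantier, Rhodes, Sheffield and Vargas appears as its fluctuation when $b\to-\infty$.
\end{abstract}

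\section{Introduction}

Kahane's multiplicative chaos \cite{Kah} gives a meaning to $e^{\gamma X(x)}dx$ when $X$ is a log-correlated Gaussian field on $\R^d$ and $\gamma^2<2d$. In the plane it is the area measure of Liouville quantum gravity \cite{DS}. The exponent is tied to the central charge $c$ of the matter fields by the relations of Knizhnik, Polyakov and Zamolodchikov \cite{KPZ},
\begin{equation}\label{kpz}
c=25-6Q^2,\qquad Q=\frac2\gamma+\frac\gamma2 .
\end{equation}
Duplantier, Rhodes, Sheffield and Vargas \cite{DRSV1,DRSV2} reached the endpoint $\gamma^2=2d$, which is $c=1$. They constructed the derivative chaos $M'$, identified it with the Seneta--Heyde limit, and proved the KPZ formula for it.

For $c>1$ the equations \eqref{kpz} have no real solution $\gamma$. This is the $c=1$ barrier. A metric still exists beyond it \cite{DG}, and so do discrete surfaces: Gwynne, Holden, Pfeffer and Remy \cite{GHPR} subdivide the plane into cells of a given quantum size, a model which is related to weighting by Laplacian determinants \cite{APPS}. The area, however, is lost. The subdivision may have infinitely many cells, and Bhatia, Gwynne and Sung \cite{BGS} showed that there is no locally finite, local and covariant area measure. They also showed that a related planar map, conditioned to be finite, becomes a tree. David \cite{David} had proposed that for $c$ slightly above $1$ a surface looks like a $c=1$ surface up to an area of order $\exp(\mathrm{const}/\sqrt{c-1})$, and like a branched polymer beyond. The question addressed here is whether there is a continuum theory at this intermediate scale, and what its area measure is.

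We answer it in every dimension. From now on $\gamma=\sqrt{2d}$. Let $X_t$ be the white noise cut-off of $X$ at scale $e^{-t}$. For a background charge $Q$, the quantum size of the ball $B(x,e^{-t})$ is $e^{X_t(x)-Qt}$. We put
\begin{equation}\label{defN}
T(x)=\inf\{t\ge0:\ X_t(x)-Qt\le -L\},\qquad N_{Q,L}(dx)=e^{-QL}\,e^{dT(x)}\,dx .
\end{equation}
The cell at $x$ has radius $e^{-T(x)}$, so $e^{dT(x)}$ is the density of cells. We let $L\to\infty$ and $Q\to\gamma$ with $Q\le\gamma$, in an arbitrary way. The outcome depends only on the limit $b$ of
\[
L-\frac\pi\omega,\qquad\text{where }\ \omega=\sqrt{\gamma^2-Q^2}.
\]
For $b=-\infty$ we prove that $\omega^{-1}\sin(\omega L)\,N_{Q,L}\to M'$ in probability. For $b=+\infty$ the mass of a cube is infinite with probability tending to one. The main result concerns finite $b$. In that case $N_{Q,L}/\gamma$ converges, with no further normalization, to an atomic measure $\M_\lambda$, where $\lambda$ is a constant multiple of $e^{\gamma b}$. Given the field, the sizes $\eta$ and positions $x$ of its finite atoms form a Poisson process of intensity
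\begin{equation}\label{intro:int}
\ell\Big(\ln\frac1{\lambda\eta}\Big)\,\frac{d\eta}{\eta^2}\,M'(dx),
\end{equation}
where $\ell$ is the Landau density. There are also atoms of infinite mass, with intensity $\lambda M'(dx)$. The density of $\eta$ in \eqref{intro:int} is of order $\eta^{-2}\ln^{-2}\eta$ at $0$ and $\eta^{-3/2}e^{-\lambda\eta/e}$ at infinity. These are the area distributions predicted for rooted $c=1$ surfaces and for rooted branched polymers. Thus \eqref{intro:int} is an exact scaling function for David's crossover.

\vspace{2mm}
\noindent{\bf The atomic measure at criticality.}
For $c<1$, surfaces with a critical density of wormholes are described by stable atomic measures directed by a subcritical chaos \cite{BJRV}. The introduction of \cite{DRSV2} asks for the counterpart at $c=1$, that is, for the measure attached to the models of \cite{GK,ST}. It suggests the intensity $\eta^{-2}d\eta\,M'(dx)$, whose total mass is infinite and has to be compensated. We find that wormholes lead instead to \eqref{intro:int} (Theorem \ref{th:touch}), and that the suggested object is the fluctuation of $\M_\lambda$ as $\lambda\to0$ (Proposition \ref{prop:landau}). The measure $\M_\lambda$ also differs from the stable measures of the glassy phase \cite{MRV}, which come from a real exponent larger than $\sqrt{2d}$.

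\vspace{2mm}
\noindent{\bf Branching Brownian motion and the method.}
The closest mathematical results concern branching Brownian motion with absorption. At the critical drift, the renormalized number of absorbed particles converges to the derivative martingale \cite{Neveu}; see also \cite{Maillard}. Slightly beyond it, Berestycki, Berestycki and Schweinsberg found the survival probability in the window of bounded $b$ \cite{BBS1}, as predicted in \cite{DerSim}. They also proved convergence of the population size to Neveu's branching process \cite{BBS2}. The law of our atoms is that of the total progeny of Neveu's process, and Corollary \ref{cor:surv} is the analogue of \cite{BBS1}. The idea of matching a sine profile to a critical front is due to Brunet and Derrida \cite{BD}.

A log-correlated field has no genealogy and satisfies no Fisher--KPP equation, and the window has to be located to within $o(1)$ in a strip of width $L$. We do not follow the population in time. We prove that a Laplace functional of the field solves a linear equation up to an error which is exponentially localized at one end of the strip. Pairing this equation with a sine gives an exact sum rule. It involves only two moments of the error, and both can be read off from the law of $M'$.

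\vspace{2mm}
\noindent{\bf Organization of the paper.}
Section \ref{sec:setup} describes the fields and Section \ref{sec:landau} the limiting measure. The main theorem is stated in Section \ref{sec:ren}. Section \ref{sec:touch} treats wormholes. Section \ref{sec:gff} covers free fields and says what is left open. All proofs are in the appendices.

\section{Setup}\label{sec:setup}

\subsection{Notations}
Cubes are half-open and parallel to the axes. A dyadic cube is a cell of a grid $2^{-n}\Z^d$. Measures may take the value $+\infty$. In Laplace transforms we use the convention
\begin{equation}\label{conv}
e^{-0\cdot m}=\lim_{\delta\downarrow0}e^{-\delta m}=\one_{\{m<\infty\}} .
\end{equation}
For $\omega=0$ we read $\sin(\omega x)/\omega$ as $x$ and $\pi/\omega$ as $+\infty$.

Let $N_n$ be random measures on $(\Omega,\F,\P)$ and let $N$ be a random measure on an extension of this space. We say that $N_n\to N$ \emph{stably} if
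\begin{equation}\label{stable}
\E\Big[\one_E\,e^{-\sum_j\delta_jN_n(A_j)}\Big]\longrightarrow\E\Big[\one_E\,e^{-\sum_j\delta_jN(A_j)}\Big]
\end{equation}
for all $E\in\F$, all finite families of disjoint dyadic cubes $A_j$ and all $\delta_j>0$. Equivalently, the masses of the cubes converge in law in $[0,\infty]$, jointly with any given random variable on $\Omega$. If $N$ is defined on $\Omega$ itself, this is convergence in probability of these masses.

\subsection{$\star$-scale invariant fields and the derivative chaos}
Let $k$ be a smooth radial covariance function with $k(0)=1$, supported in the unit ball. Let $(X_t(x))_{t\ge0,x\in\R^d}$ be the centered Gaussian field with
\[
\E[X_s(x)X_t(y)]=\int_0^{s\wedge t}k(e^r(x-y))\,dr,
\]
and let $(\F_t)$ be its filtration. We take a version for which $X$ and $\nabla_xX$ are continuous. The field is stationary in $x$, and $t\mapsto X_t(x)$ is a standard Brownian motion. Moreover:
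\begin{itemize}
\item[(S)] the field $(X_{t+s}-X_t)(e^{-t}x)$, indexed by $(s,x)$, is a copy of $X$ independent of $\F_t$;
\item[(I)] the restrictions of $X$ to two subsets of $\R^d$ at distance at least $1$ are independent.
\end{itemize}
Put $M_t(dx)=e^{\gamma X_t(x)-dt}dx$ and $M'_t(dx)=(\gamma t-X_t(x))M_t(dx)$. The only facts about critical chaos needed for the main theorem are the following.

\begin{theorem}[\cite{DRSV1}; see also \cite{DRSV2}]\label{th:drsv}
There is an atomless random Radon measure $M'$ of full support such that, for every cube $A$, almost surely as $t\to\infty$,
\[
M'_t(A)\to M'(A),\qquad M_t(A)\to0,\qquad \sup_{x\in A}X_t(x)-\gamma t\to-\infty .
\]
\end{theorem}
The convergence is stated there for open sets. By stationarity a fixed hyperplane carries no mass, so it holds for cubes.

\section{The Landau chaos}\label{sec:landau}

The Landau density $\ell$ is the totally asymmetric $1$-stable density characterized by
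\[
\int_\R e^{-\tau x}\ell(x)\,dx=e^{\tau\ln\tau},\qquad\tau>0 .
\]
For $\lambda>0$ and $\delta\ge0$, let $\Phi_\lambda(\delta)$ be the unique solution $\tau\ge\lambda$ of
\begin{equation}\label{Phi}
\tau\ln(\tau/\lambda)=\delta .
\end{equation}
In terms of Lambert's function, $\Phi_\lambda(\delta)=\delta/W(\delta/\lambda)$ and $\Phi_\lambda(0)=\lambda$. Let $\nu_\lambda$ be the measure on $(0,\infty]$ with density $\eta^{-2}\ell(-\ln(\lambda\eta))$ on $(0,\infty)$ and with mass $\lambda$ at $\infty$.

\begin{definition}
Let $\mu$ be a random Radon measure on $\Omega$. Given $\F$, let $(\eta_i,x_i)$ be a Poisson process of intensity $\nu_\lambda\otimes\mu$. We put $\M_\lambda[\mu]=\sum_i\eta_i\delta_{x_i}$, and we call $\M_\lambda=\M_\lambda[M']$ the Landau chaos.
\end{definition}

\begin{proposition}\label{prop:landau}
\begin{enumerate}
\item For every cube $A$ and $\delta\ge0$,
\[
\E\big[e^{-\delta\M_\lambda[\mu](A)}\,\big|\,\F\big]=e^{-\Phi_\lambda(\delta)\mu(A)} .
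\]
The sum $\M^{\rm f}_\lambda$ of the finite atoms of $\M_\lambda$ has conditional mean $M'$.
\item The density of $\nu_\lambda$ is equivalent to $\eta^{-2}(\ln\eta)^{-2}$ as $\eta\to0$, and to $\sqrt{\lambda/(2\pi e)}\,\eta^{-3/2}e^{-\lambda\eta/e}$ as $\eta\to\infty$.
\item For $0<q<1$, we have $\E[\M^{\rm f}_\lambda(B(0,r))^q]=r^{2dq-dq^2+o(1)}$ as $r\to0$.
\item Let $\lambda=\Lambda e^{-\Lambda}$ with $\Lambda\to\infty$. Then, for $\delta>0$, almost surely,
\[
\E\big[e^{-\delta(\Lambda^2\M_\lambda-\Lambda M')(A)}\,\big|\,\F\big]\longrightarrow e^{\delta\ln\delta\;M'(A)} .
\]
\end{enumerate}
\end{proposition}

By the third item, the Landau chaos has the critical KPZ spectrum. The limit in the fourth item is the compensated sum of a Poisson process of intensity $\eta^{-2}d\eta\,M'(dx)$, which is the object proposed in \cite{DRSV2}. Note also that $a\M_\lambda[\mu]$ has the law of $\M_{\lambda/a}[a\mu]$. So $1/\lambda$ is a unit of area that survives in the limit, and up to the choice of this unit there is a single theory.

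\section{Renormalization}\label{sec:ren}

The position of the window involves one constant, whose existence is a by-product of the proof.

\begin{proposition}\label{prop:cstar}
There is a real number $c_*$, depending only on $k$ and $d$, such that
\[
1-\E\big[e^{-sM'([0,1)^d)}\big]=s\Big(\frac1\gamma\ln\frac1s+c_*+o(1)\Big)\qquad\text{as }s\downarrow0 .
\]
\end{proposition}

\begin{theorem}\label{th:main}
Consider a sequence of parameters with $L\to\infty$, $Q\le\gamma$ and $Q\to\gamma$. Put $\omega=\sqrt{\gamma^2-Q^2}$, and assume that $L-\pi/\omega\to b\in[-\infty,\infty]$. Let $N_{Q,L}$ be given by \eqref{defN}.
\begin{enumerate}
\item If $b=-\infty$, then for every dyadic cube $A$,
\[
\frac{\sin(\omega L)}{\omega}\,N_{Q,L}(A)\longrightarrow M'(A)\quad\text{in probability.}
\]
\item If $b\in\R$, then
\[
\frac1\gamma\,N_{Q,L}\longrightarrow\M_\lambda\quad\text{stably, with }\ \lambda=e^{\gamma(b+c_*)} .
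\]
Moreover \eqref{stable} remains true when some $\delta_j$ vanish, with the convention \eqref{conv}.
\item If $b=+\infty$, then $\P(N_{Q,L}(A)=\infty)\to1$ for every dyadic cube $A$.
\end{enumerate}
\end{theorem}

For $Q=\gamma$ the first item reads $L\,N_{\gamma,L}\to M'$. This is a Seneta--Heyde theorem for a cut-off of fixed quantum size. The last sentence of the second item says that the infinite atoms are already infinite before the limit is taken:

\begin{corollary}\label{cor:surv}
If $b\in\R$, then $\P(N_{Q,L}(A)<\infty)\to\E[e^{-\lambda M'(A)}]$ for every dyadic cube $A$.
\end{corollary}

\section{Surfaces with wormholes}\label{sec:touch}

In the models of \cite{GK,ST}, spheres touch at points and form a tree. We use the following formulation. The number $n_0\ge1$ of edges of a sphere is random, with
\begin{equation}\label{tail}
\E[n_0]<\infty,\qquad\P(n_0>x)=\chi(x)/x,\qquad\chi\text{ slowly varying.}
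\end{equation}
The prediction for $c=1$ is $\chi(x)\sim\mathrm{const}/\ln^2x$. A Poisson number of new independent spheres, of mean $g$, is attached to each edge, and so on recursively. The \emph{load} of an edge is $1$ plus the total number of edges of the spheres that descend from it. It may be infinite. The critical coupling is $g_c=1/\E[n_0]$.

Start from a sphere with $n$ edges, placed at points $z_e$ of a compact metric space, and grow the trees independently of these positions. Assume that $\mu_n=n^{-1}\sum_e\delta_{z_e}$ converges in law to a random measure $\mu$. Let $V_n=\sum_e\mathrm{load}(e)\,\delta_{z_e}$ be the area of the whole surface, seen from this sphere. Finally, put $H(t)=\int_0^\infty e^{-tx}\P(n_0>x)\,dx$, so that $g_c=1/H(0)$.

\begin{theorem}\label{th:touch}
Assume \eqref{tail}, and let $f>0$ be continuous. If $g=1/H(\lambda/n)$ and $a_n=n/(g\chi(n))$, then
\[
\E\Big[\exp\Big(-\frac1{a_n}\int f\,dV_n\Big)\Big]\longrightarrow\E\Big[\exp\Big(-\int\Phi_\lambda(f)\,d\mu\Big)\Big],
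\]
which is the Laplace functional of $\M_\lambda[\mu]$. If instead $g=g_c$, then $V_n/a'_n$ converges in law to $\mu$ for suitable constants $a_n'$.
\end{theorem}

At the critical coupling itself, wormholes thus leave the area measure unchanged. This agrees with the condensation found for critical Cauchy trees in \cite{KR}. When $\chi(x)\sim\mathrm{const}/\ln^2x$, atoms appear in a window of width of order $1/\ln^2n$, at distance of order $1/\ln n$ above $g_c$. For Fortuin--Kasteleyn maps with $q=4$, convergence of the embedded area measure to the critical Liouville measure is the subject of the preprint \cite{OAI}. We do not verify \eqref{tail} for a particular model of maps.

\section{Two-dimensional free fields}\label{sec:gff}

The main theorem is stable under continuous perturbations, which need not be independent of $X$.

\begin{theorem}\label{th:gen}
Let $D\subset\R^d$ be open and $\widetilde X_t=X_t+G_t$. Assume that, almost surely, $G_t(x)$ is continuous on $\R_+\times D$ and converges locally uniformly to some $G$ as $t\to\infty$. Define $N_{Q,L}$ by \eqref{defN} with $\widetilde X$ in place of $X$. Then Theorem \ref{th:main} holds, for cubes with closure in $D$, with $M'$ replaced by $\widetilde M'=e^{\gamma G}M'$ and $\M_\lambda$ by $\M_\lambda[\widetilde M']$.
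\end{theorem}

By Theorem \ref{th:drsv}, $\widetilde M'$ is the limit of $(\gamma t-\widetilde X_t)e^{\gamma\widetilde X_t-dt}dx$, so it is the derivative chaos of $\widetilde X$.

Junnila, Saksman and Webb \cite[Theorem A]{JSW} proved that two centered Gaussian fields whose locally integrable covariances differ by a kernel in $H^{s}_{\rm loc}$, $s>d$, can be coupled on any relatively compact subdomain so as to differ by a continuous function. The covariance of $X_\infty$ is $-\ln|x-y|$ plus a smooth function. Hence every field with covariance $-\ln|x-y|$ plus such a kernel can be written locally as $X_\infty+G$, and Theorem \ref{th:gen} applies to its cut-off $X_t+G$. This includes the Dirichlet free field in a planar domain. There $\omega^2=(c-1)/6$, and we obtain:

\begin{corollary}[Liouville quantum gravity as $c\downarrow1$]
Consider the Gaussian free field with the above cut-off. Let $c\downarrow1$ and $L=\pi\sqrt{6/(c-1)}+b$. Then
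\[
\exp\Big(-\frac{2\pi\sqrt6}{\sqrt{c-1}}\Big)\,e^{2T(x)}\,dx\ \longrightarrow\ 2e^{2b}\,\M_\lambda[\widetilde M']\quad\text{stably, with }\lambda=e^{2(b+c_*)}.
\]
\end{corollary}
Indeed $QL=2\pi/\omega+2b+o(1)$. The constant $2\pi\sqrt6$ is the one given by the model renormalization flow of \cite{David}.

\subsection*{What is not proved}
The results concern white noise cut-offs and their convergent perturbations. We expect that other cut-offs, such as the dyadic squares of \cite{GHPR,APPS}, change only $c_*$ and a multiplicative constant, but we do not prove this. We also prove nothing about the metric structure of the limit, nor about a fixed $c>1$.

\appendix

\section{Auxiliary results}

Fix $z\in\R^d$. For an integer $i\ge0$, let $S_i$ and $\Delta_i$ be the suprema of
\[
|X_s(x)-X_i(x)|\qquad\text{and}\qquad e^{-i}|\nabla(X_s-X_i)(x)|
\]
over $s\in[i,i+1]$ and $|x-z|\le3\sqrt d\,e^{-i}$. By (S), the pair $(S_i,\Delta_i)$ is independent of $\F_i$ and its law does not depend on $i$. It is $\F_{i+1}$-measurable, and it has Gaussian tails by Fernique's theorem.

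\begin{lemma}\label{lem:max}
Let $R$ be a cube of side at most $3e^{-t}$, and put $D=e^{-t}\sup_R|\nabla X_t|$. For $p>0$,
\[
\E\exp\big(p\sup_RX_t+D\big)\le C_p\,e^{p^2t/2}.
\]
\end{lemma}
\begin{proof}
Take $z\in R$. Then $\sup_RX_t\le X_t(z)+3\sqrt d\,D$ and $D\le\sum_{i<t}e^{i-t}\Delta_i$. The resulting upper bound factorizes over unit time intervals. The interval $[i,i+1]\subset[0,t]$ contributes at most $e^{p^2/2}(1+C_pe^{i-t})$, and the last incomplete interval contributes at most a constant.
\end{proof}

\begin{lemma}\label{lem:poisson}
Let $\xi_R\in[0,1]$ be random variables indexed by finitely many unit cubes of the grid $\Z^d$. Write $R\sim R'$ if the closures of $R$ and $R'$ meet. Assume that $\xi_R$ is independent of $(\xi_{R'})_{R'\not\sim R}$. Then
\[
\Big|\E\prod_R(1-\xi_R)-e^{-\sum_R\E\xi_R}\Big|\le\sum_{R\sim R'}\E\xi_R\,\E\xi_{R'}+\sum_{R\sim R',\,R\ne R'}\E[\xi_R\xi_{R'}],
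\]
where the sums are over ordered pairs.
\end{lemma}
This is the Chen--Stein bound \cite[Theorem 1]{AGG} for the probability of no success, applied to conditionally independent Bernoulli variables of parameters $\xi_R$.

Finally, let $Y_t=y+X_t(x)-Qt$, and let $B$ be a standard Brownian motion started from $y$ under $\mathbf E_y$. Since $d-Q^2/2=\omega^2/2$, Girsanov's theorem gives
\begin{equation}\label{girs}
\E\big[e^{QY_\tau+d\tau}F(Y);\tau<\infty\big]=e^{Qy}\,\mathbf E_y\big[e^{\omega^2\tau/2}F(B);\tau<\infty\big]
\end{equation}
for every stopping time $\tau$ of the path and every $F\ge0$ depending on the path up to time $\tau$.

\section{Proofs of Section \ref{sec:ren}}

\subsection{The Laplace functional}

We allow an arbitrary initial height. For a bounded measurable function $g$, put
\[
Y_t(x)=g(x)+X_t(x)-Qt,\qquad T(x)=\inf\{t\ge0:Y_t(x)\le-L\},
\]
\[
m_g(A)=\int_Ae^{QY_{T(x)}(x)+dT(x)}\,dx .
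\]
Thus $m_0=N_{Q,L}$. The integrand is $e^{Qg(x)}$ if $g(x)\le-L$, and $e^{-QL+dT(x)}$ otherwise. Two properties will be used constantly.

\emph{Monotonicity.} The integrand is a nondecreasing function of the path $Y(x)$.

\emph{Restarting.} Let $A$ be an $\F_t$-measurable set on which $T>t$. By (S) and a change of variables, $m_g(A)=m'_{g'}(e^tA)$. Here $g'=Y_t(e^{-t}\cdot)$, and $m'$ is built with the same $Q$ and $L$ from a copy of $X$ independent of $\F_t$.

For $\delta\ge0$ we define
\[
\xi_g(A)=1-e^{-\delta m_g(A)},\qquad P_g(A)=\E[\xi_g(A)],
\]
and, for constant heights $y\in\R$,
\[
u(y)=P_y([0,1)^d),\qquad w(y)=e^{-Qy}u(y).
\]
The set function $\xi_g$ is subadditive, and $u$ is nondecreasing. We also put
\[
s(y)=\frac{\sin(\omega(y+L))}{\omega},\quad\sigma=s(0),\quad\kappa=\frac1{12d},\quad\beta=\gamma-\kappa,\quad\theta=\frac{\beta^2}2-\beta Q+d .
\]
Note that $\theta=\frac12(Q-\beta)^2+\frac12\omega^2\ge0$.

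\medskip
\noindent\emph{Standing assumptions.} We fix $K\ge1$ and assume that
\begin{equation}\label{standing}
L-\pi/\omega\le K,\qquad0\le\delta\le K(1+|\sigma|).
\end{equation}
We also assume that $L$ is large and $Q$ is close to $\gamma$, so that $Q-\beta\ge\kappa/2$ and $\theta\le1/4$. The constants $C,c>0$ and those implied by $O(\cdot)$ depend only on $d$, $k$ and $K$. In particular $\delta\le CL$. The estimates for $\delta=0$ follow from those for $\delta>0$ by letting $\delta\downarrow0$ with $Q$ and $L$ fixed.

The proof has four steps. We bound $u$ a priori, and deduce that $P_g$ is almost additive at low heights. This gives a linear equation for $w$ and a sum rule. We then express the limits of $u$ in terms of $M'$. Last, we solve the sum rule.

\subsection{A priori bound and additivity}

\begin{lemma}\label{lem:apriori}
For all $y\in\R$ we have $w(y)\le C(1+|y|)$. In particular $u(y)\le Ce^{\beta y}$.
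\end{lemma}
\begin{proof}
Put $a=-K-5$. For $y\ge a$ we use $u\le1$. For $y\le-L$ we use $u(y)\le\delta e^{Qy}$ and $\delta\le CL$. So let $-L<y<a$.

The interval $(l,r)=(-L-2,a+2)$ has length at most $\pi/\omega-1$. For $0\le x\le\pi/\omega$ we have
\begin{equation}\label{sine}
\omega^{-1}\sin(\omega x)\ge\tfrac2\pi\min(x,\pi/\omega-x).
\end{equation}
Hence $\omega^{-1}\sin(\omega(r-l))\ge c$ and $s(a)\ge c$. As $s$ is $1$-Lipschitz, \eqref{standing} gives $\delta\le Cs(a)$.

Let $\mathcal E$ be the event that $Y(x)$ reaches $a$ before $-L$ for some $x\in[0,1)^d$. Outside $\mathcal E$, all the mass comes from points whose path reaches $-L$ first. By \eqref{girs},
\[
u(y)\le\P(\mathcal E)+\delta e^{Qy}\,\frac{\sin(\omega(a-y))}{\sin(\omega(a+L))}\le\P(\mathcal E)+C|y|e^{Qy}.
\]

To bound $\P(\mathcal E)$, fix $n\ge0$ and cover the unit cube by $Ce^{dn}$ balls $B(z,e^{-n})$. Suppose that the path of some $x\in B(z,e^{-n})$ leaves $(-L,a)$ through $a$ at a time in $[n,n+1)$. Let $i\le n$ be the first index with $\Delta_i\ge n-i$. For $t\le i$,
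\[
|Y_t(x)-Y_t(z)|\le\sum_{j<i}(n-j)e^{j-n}<1 .
\]
Therefore the following three events occur: $\Gamma_i=\{Y_t(z)\in(-L-1,a+1)\text{ for all }t\le i\}$, $\{\Delta_i\ge n-i\}$, and $\{Y_i(z)+S_i+\dots+S_n\ge a-1\}$. By Markov's inequality and independence, the probability of their intersection is at most
\[
C\,\E\big[e^{2\gamma Y_i(z)};\Gamma_i\big]\ \E\big[e^{2\gamma(S_i+\dots+S_n)};\Delta_i\ge n-i\big].
\]
The last factor is at most $C^{n-i+1}e^{-c(n-i)^2}$. We sum over the balls and over $n\ge i$, and then use \eqref{girs}:
\[
\P(\mathcal E)\le C\sum_{i\ge0}e^{di}\,\E\big[e^{2\gamma Y_i(z)};\Gamma_i\big]\le Ce^{Qy}\sum_{i\ge0}e^{\omega^2i/2}\,\mathbf E_y\big[e^{\gamma B_i};\Gamma_i\big].
\]
With a fixed positive probability, $B$ moves by less than $1$ during $[i,i+1]$. So the last sum is at most $C\int_l^r\mathcal G(y,v)e^{\gamma v}dv$, where $\mathcal G$ is the Dirichlet Green function of $-\frac12(\partial^2+\omega^2)$ on $(l,r)$:
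\[
\mathcal G(y,v)=\frac{2\sin(\omega(y\wedge v-l))\,\sin(\omega(r-y\vee v))}{\omega\sin(\omega(r-l))}.
\]
Since $\sin(\omega(p-l))\le\sin(\omega(r-l))+\omega(r-p)$ for $p\in(l,r)$, we have $\mathcal G(y,v)\le C(1+|y|)(1+|v|)$. This proves the first claim. The second follows from $Q-\beta\ge\kappa/2$ and $u\le1$.
\end{proof}

\begin{lemma}\label{lem:add}
Let $y\le0$ and let $n$ be an integer with $1\le n\le4e^{\kappa|y|}$. Let $(A_i)$ be distinct cells of the grid $n^{-1}\Z^d$, all contained in one cube of side $3$, and assume that $g\le y$ on them. Then
\[
0\le\sum_iP_g(A_i)-P_g\Big(\bigcup_iA_i\Big)\le Ce^{(\gamma+\kappa)y}.
\]
In particular, for such $y$ and $n$,
\begin{equation}\label{small}
n^dP_y([0,1/n)^d)=u(y)+O(e^{(\gamma+\kappa)y}).
\end{equation}
\end{lemma}
\begin{proof}
The lower bound is subadditivity. For the upper bound, we first show that if $R,R'$ are cubes of side $r\le1$ at distance at least $r$, then
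\begin{equation}\label{two}
\E[\xi_y(R)]\le Cr^{d-\theta}e^{\beta y},\qquad\E[\xi_y(R)\xi_y(R')]\le Ce^{2\beta y}.
\end{equation}
Put $t=\ln(1/r)$. Since $Y_T\le-L$ and $\delta\le CL$, we have $\delta e^{QY_T}\le Ce^{\beta Y_T}$. We treat the points stopped before time $t$ with this bound, and the others by restarting, monotonicity and Lemma \ref{lem:apriori}. This gives
\[
\E[\xi_y(R)\,|\,\F_t]\le Z(R):=C\int_Re^{\beta Y_T+dT}\one_{\{T\le t\}}\,dx+Ce^{\beta\sup_RY_t}.
\]
The process $e^{\beta Y_s+(d-\theta)s}$ is a martingale, so the integral has mean at most $r^{d-\theta}e^{\beta y}$. The integral is also bounded by $e^{\beta y}$, because $Y_T\le y$. By Lemma \ref{lem:max}, the second term has mean at most $Cr^{d-\theta}e^{\beta y}$. Its second moment is at most $Ce^{2\beta y}e^{2\beta(\beta-Q)t}\le Ce^{2\beta y}$. Thus $\E Z(R)\le Cr^{d-\theta}e^{\beta y}$ and $\E Z(R)^2\le Ce^{2\beta y}$. By (S) and (I), $\xi_y(R)$ and $\xi_y(R')$ are independent given $\F_t$. Now \eqref{two} follows from the Cauchy--Schwarz inequality.

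Let $j=\lceil e^{3\kappa|y|}\rceil$ and cut each $A_i$ into cubes of side $r=1/(nj)$. Then $1/r\le8e^{4\kappa|y|}$. Let $A_i^\circ$ be the union of those small cubes that do not touch $\partial A_i$. In total at most $Cr^{-d}/j$ small cubes are discarded, and the sets $A_i^\circ$ are at mutual distance at least $r$. We use $\xi_g\le\xi_y$, \eqref{two}, and the inequality $1-\prod(1-\xi_i)\ge\sum\xi_i-\sum_{i\ne i'}\xi_i\xi_{i'}$ to get
\[
\sum_iP_g(A_i)\le\sum_iP_g(A_i^\circ)+Cj^{-1}r^{-\theta}e^{\beta y},\qquad
P_g\Big(\bigcup_iA_i\Big)\ge\sum_iP_g(A_i^\circ)-Cr^{-2d}e^{2\beta y}.
\]
The first error is $O(e^{(\beta+2\kappa)y})=O(e^{(\gamma+\kappa)y})$, because $\theta\le1/4$. The second is $O(e^{(2\beta-8d\kappa)y})$, and $2\beta-8d\kappa\ge\gamma+\kappa$ because $(8d+3)\kappa<1<\gamma$. Finally \eqref{small} follows by stationarity.
\end{proof}

\subsection{The linear equation and the sum rule}

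Let $h=\ln2$, and let $p_t$ be the centered Gaussian density of variance $t$. With $T$ the hitting time of $(-\infty,-L]$ by $B$, define
\[
\mathcal Pw(y)=e^{\omega^2h/2}\,\mathbf E_y[w(B_h);T>h],\qquad J(y)=\mathbf E_y[e^{\omega^2T/2};T\le h].
\]
On $(-L,\infty)$ the operator $\mathcal P$ has the symmetric kernel $e^{\omega^2h/2}\big(p_h(y-v)-p_h(y+v+2L)\big)$, and $\mathcal Ps=s$. On $(-\infty,-L]$ we have $\mathcal Pw=0$ and $J=1$. Put
\[
\rho=(w-\mathcal Pw-\delta J)\,\one_{(-L,\infty)} .
\]

\begin{lemma}\label{lem:eq}
We have $|\rho(y)|\le Ce^{-\kappa|y|/10}$ for all $y$, and
\begin{equation}\label{sumrule}
\delta=-\frac2h\int\rho(y)s(y)\,dy .
\end{equation}
\end{lemma}
\begin{proof}
The explicit law of $T$ gives $J(y)+|J'(y)|\le Ce^{-c(y+L)^2}$ for $y>-L$. Combine this with $\delta\le CL$, the formula for the kernel and Lemma \ref{lem:apriori}. It follows that the continuous function $\mathcal Pw+\delta J$, and its Lipschitz constant, are $O(1+|y|)$ on $[y-1,y+1]$.

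Since $u\le1$, we have $w(v)\le e^{-Qv}$ for all $v$. So for $y\ge0$ each of the three terms of $\rho(y)$ is $O(e^{-y})$.

Let now $-L<y\le0$. Put $n=2\lceil e^{\kappa|y|/4}\rceil$, $R=[0,1/n)^d$ and $\varepsilon=n^{-1/2}$. Let $\Psi(y')$ be the value that $P_{y'}(R)$ takes when $X_t(x)$ is replaced by $X_t(0)$ for $t\le h$, the increments after time $h$ being unchanged. On $R$ this replacement moves the paths by at most $\sqrt d\,\Delta_0/n$, which is less than $\varepsilon$ outside an event of probability $Ce^{-cn}$. By monotonicity,
\begin{equation}\label{sand}
\Psi(y-\varepsilon)-Ce^{-cn}\le P_y(R)\le\Psi(y+\varepsilon)+Ce^{-cn}.
\end{equation}
Let $|y'-y|\le1$ and $Y_t=y'+X_t(0)-Qt$. Restarting at time $h$ gives
\[
\Psi(y')=\E\Big[1-\exp\big(-\delta n^{-d}e^{QY_T+dT}\big);T\le h\Big]+\E\Big[P_{Y_h}([0,2/n)^d);T>h\Big].
\]
We multiply by $n^d$. In the first term $\delta e^{QY_T}\le Ce^{\beta y}$, so linearizing the exponential costs $O(e^{2\beta y})$. In the second term, on $\{Y_h\le y/4\}$, we may apply \eqref{small} with $n/2$ in place of $n$. It gives $n^dP_{Y_h}([0,2/n)^d)=2^du(Y_h)+O(e^{(\gamma+\kappa)Y_h})$. The event $\{Y_h>y/4\}$ contributes $O(n^de^{-cy^2})$. By \eqref{girs} we conclude that
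\[
n^d\Psi(y')=e^{Qy'}(\mathcal Pw+\delta J)(y')+O(e^{(\gamma+\kappa)y}).
\]
We insert this in \eqref{sand}, and use \eqref{small} for $n^dP_y(R)$ and the Lipschitz bound above:
\[
|\rho(y)|\le C\varepsilon(1+|y|)+Ce^{\kappa y}+Cn^de^{-cn}e^{Q|y|}.
\]
As $\varepsilon\le e^{-\kappa|y|/8}$, this proves the bound on $\rho$.

For the sum rule, the symmetry of $\mathcal P$ and $\mathcal Ps=s$ give $\int_{-L}^\infty s\,(w-\mathcal Pw)=0$. The integrals converge because $w(y)\le e^{-Qy}$. Starting from $-L+x$, the density of $T$ at $t$ is $-p_t'(x)$, and
\[
\int_0^\infty\frac{\sin\omega x}{\omega}\,(-p_t'(x))\,dx=\int_0^\infty\cos(\omega x)\,p_t(x)\,dx=\tfrac12e^{-\omega^2t/2}.
\]
Hence $\int_{-L}^\infty sJ=h/2$, and \eqref{sumrule} follows.
\end{proof}

From now on $(Q,L,\delta)$ runs through a sequence satisfying \eqref{standing}, with $L\to\infty$ and $Q\to\gamma$. We call the sequence \emph{convergent} if $u$ has a pointwise limit $u_\infty$. By Helly's theorem, every sequence has a convergent subsequence.

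\begin{lemma}\label{lem:limit}
For a convergent sequence there are numbers $\alpha\ge0$ and $\zeta\in\R$ such that
\begin{align}
e^{-\gamma y}u_\infty(y)&=\alpha|y|+\zeta+o(1)&&\text{as }y\to-\infty,\label{front}\\
\delta&=\sigma\,(\alpha+o(1))+\zeta\cos(\omega L)+o(1)&&\text{along the sequence.}\label{match}
\end{align}
\end{lemma}
\begin{proof}
Put $w_\infty(y)=e^{-\gamma y}u_\infty(y)$. By Lemma \ref{lem:apriori} and dominated convergence, $\rho$ converges pointwise to $\rho_\infty=w_\infty-p_h*w_\infty$. Define
\[
\alpha=-\frac2h\int\rho_\infty(y)\,dy,\qquad\zeta=-\frac2h\int y\,\rho_\infty(y)\,dy .
\]
We have $s(y)=\sigma\cos(\omega y)+\cos(\omega L)\sin(\omega y)/\omega$ and $\omega\to0$. So \eqref{match} follows from Lemma \ref{lem:eq} and dominated convergence.

The function $U=h^{-1}\int_0^hp_t*w_\infty\,dt$ tends to $0$ at $+\infty$ and satisfies $\frac12U''=-\rho_\infty/h$ in the sense of distributions. Therefore
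\[
U(y)=-\frac2h\int_y^\infty(v-y)\rho_\infty(v)\,dv=\alpha|y|+\zeta+o(1)\qquad\text{as }y\to-\infty .
\]
Let $\varphi$ be the even Schwartz function with Fourier transform $\widehat\varphi(q)=(hq^2/2)/(e^{hq^2/2}-1)$. It has integral $1$, and $\varphi*h^{-1}\int_0^hp_t\,dt=p_h$. Hence $w_\infty=\varphi*U+\rho_\infty$. Convolution with $\varphi$ preserves affine functions, which gives \eqref{front}. Finally $\alpha\ge0$ because $u_\infty\ge0$.
\end{proof}

We call $\alpha$ the \emph{slope} of the convergent sequence.

\subsection{Identification of the limit}

\begin{proposition}\label{prop:ident}
Let $A_1,\dots,A_p$ be disjoint dyadic cubes and $y_1,\dots,y_p\in\R$. Assume that each sequence $(Q,L,\delta_j)$ is convergent, with slope $\alpha_j$. Then, for every event $E$,
\[
\E\Big[\one_E\exp\Big(-\sum_j\delta_jm_{y_j}(A_j)\Big)\Big]\longrightarrow\E\Big[\one_E\exp\Big(-\sum_j\alpha_je^{\gamma y_j}M'(A_j)\Big)\Big].
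\]
\end{proposition}
\begin{proof}
In this proof constants may also depend on the $A_j$, the $y_j$ and the limits $u_\infty$, but not on $t$. Since $\P(E|\F_t)\to\P(E|\F_\infty)$ in $L^1$, it is enough to treat $E\in\F_{t_0}$ for a fixed $t_0$.

Fix a multiple $t\ge t_0$ of $h$, so large that each $e^tA_j$ is a union of unit cubes $R$ of the grid $\Z^d$. Put $\bar g(x)=X_t(e^{-t}x)-\gamma t$. Let $R^*$ be the cube of side $3$ concentric with $R$, and put
\[
y_R=1+\max_jy_j+\sup_{R^*}\bar g,\qquad D_R=\sup_{R^*}|\nabla\bar g|,\qquad\mathcal R_t=\sum_R(1+D_R)\,e^{(\gamma+\kappa/2)y_R}.
\]
There are $O(e^{dt})$ cubes, so Lemma \ref{lem:max} gives $\E\sum_R(1+D_R)e^{\gamma y_R}\le C$. By Theorem \ref{th:drsv}, $\max_Ry_R\to-\infty$ as $t\to\infty$. Hence $\mathcal R_t\to0$ in probability.

We condition on $\F_t$ and assume that $\max_Ry_R\le0$. For large $L$, no point of $\bigcup A_j$ is stopped before time $t$. After restarting, the initial height on $e^tA_j$ is $g=y_j+\bar g+(\gamma-Q)t$, and $g\le y_R$ on $R^*$ once $(\gamma-Q)t\le1$. The conditional expectation of $\exp(-\sum_j\delta_jm_{y_j}(A_j))$ is then $\E\prod_R(1-\xi_R)$. Here $g$ is regarded as deterministic, and $\xi_R=\xi_g(R)$ is formed with $\delta_j$ when $R\subset e^tA_j$.

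By (I) we may apply Lemma \ref{lem:poisson}. For $R\sim R'$, Lemma \ref{lem:apriori} gives $\E\xi_R\,\E\xi_{R'}\le Ce^{2\beta y_R}$. If moreover $R\ne R'$, we raise the two values of $\delta$ to the larger one and use Lemma \ref{lem:add} with $n=1$:
\[
\E[\xi_R\xi_{R'}]\le P_g(R)+P_g(R')-P_g(R\cup R')\le Ce^{(\gamma+\kappa)y_R}.
\]
Consequently
\begin{equation}\label{poi}
\E\prod_R(1-\xi_R)=\exp\Big(-\sum_R\E\xi_R\Big)+O(\mathcal R_t).
\end{equation}

Next, cut $R\subset e^tA_j$ into cubes $R_i$ of side $1/n$, where $n=\lceil e^{\kappa|y_R|}\rceil$. By Lemma \ref{lem:add}, monotonicity and \eqref{small},
\[
n^{-d}\sum_iu\big(\inf_{R_i}g\big)-Ce^{(\gamma+\kappa)y_R}\le\E\xi_R\le n^{-d}\sum_iu\big(\sup_{R_i}g\big)+Ce^{(\gamma+\kappa)y_R}.
\]
We pass to the limit along the sequence, with $t$ fixed. Then $g\to g_\infty=y_j+\bar g$ uniformly. As $u$ is monotone, the lower and upper limits of $\E\xi_R$ satisfy the same bounds with $u_\infty(\inf_{R_i}g_\infty-1/n)$ and $u_\infty(\sup_{R_i}g_\infty+1/n)$. These two arguments are at most $y_R$, and they differ from $g_\infty(x)$ by $O((1+D_R)/n)$ for $x\in R_i$.

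By \eqref{front}, $u_\infty(v)=\alpha_j|v|e^{\gamma v}+O(e^{\gamma v})$ for $v\le0$. The functions $|v|e^{\gamma v}$ and $e^{\gamma v}$ have Lipschitz constant $O((1+|y_R|)e^{\gamma y_R})$ on $(-\infty,y_R]$. So the lower and upper limits of $\E\xi_R$ are both equal to
\[
\alpha_j\int_R|g_\infty|e^{\gamma g_\infty}+O\Big(\int_Re^{\gamma g_\infty}\Big)+O\big((1+D_R)e^{(\gamma+\kappa/2)y_R}\big).
\]
A change of variables gives $\int_{e^tA_j}|g_\infty|e^{\gamma g_\infty}=e^{\gamma y_j}\big(M'_t(A_j)-y_jM_t(A_j)\big)$. Therefore the lower and upper limits of $\sum_R\E\xi_R$ are
\[
\sum_j\alpha_je^{\gamma y_j}M'_t(A_j)+O\Big(\sum_jM_t(A_j)+\mathcal R_t\Big).
\]
We insert this in \eqref{poi}. The conditional expectations lie in $[0,1]$, so we can integrate on $E$ with Fatou's lemma in both directions. We then let $t\to\infty$ and use Theorem \ref{th:drsv}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:cstar} and Theorem \ref{th:main}}

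Put $F(s)=1-\E[e^{-sM'([0,1)^d)}]$, a strictly increasing function with $F(0)=0$. Proposition \ref{prop:ident}, applied to the unit cube, shows that every convergent sequence satisfies
\begin{equation}\label{uF}
u_\infty(y)=F(\alpha e^{\gamma y}),\qquad y\in\R .
\end{equation}

Take first $Q=\gamma$ and $\delta=L$, so that $\sigma=L$. Along a convergent subsequence, \eqref{match} forces $\alpha=1$. Then \eqref{front} and \eqref{uF} give $e^{-\gamma y}F(e^{\gamma y})=|y|+\zeta+o(1)$ as $y\to-\infty$. This is Proposition \ref{prop:cstar}, with $c_*$ equal to this $\zeta$.

For a general convergent sequence, we compare \eqref{front} and \eqref{uF} with Proposition \ref{prop:cstar} and obtain
\begin{equation}\label{zeta}
\zeta=\alpha\Big(c_*-\frac1\gamma\ln\alpha\Big),
\end{equation}
where the right-hand side is $0$ if $\alpha=0$.

\medskip
\noindent\emph{The case $b=-\infty$.} By \eqref{sine}, $\sigma\to\infty$. Take $\delta=\sigma\delta'$ with $\delta'>0$ fixed. By \eqref{match}, every convergent subsequence has slope $\delta'$. Proposition \ref{prop:ident} now shows that $\sigma N_{Q,L}\to M'$ stably, hence in probability.

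\medskip
\noindent\emph{The case $b\in\R$.} Here $\sigma\to-b$ and $\cos(\omega L)\to-1$. Consider a convergent sequence along which $\delta\to\delta_\infty\in[0,\infty)$. By \eqref{match}, $\delta_\infty=-b\alpha-\zeta$. With \eqref{zeta} this becomes
\begin{equation}\label{key}
\gamma\delta_\infty=\alpha\ln(\alpha/\lambda),\qquad\lambda=e^{\gamma(b+c_*)} .
\end{equation}
If $\delta_\infty>0$, the only solution is $\alpha=\Phi_\lambda(\gamma\delta_\infty)$.

For $\delta=0$, \eqref{key} leaves the two possibilities $\alpha=0$ and $\alpha=\lambda$. Suppose that $\alpha=0$ along some subsequence. Then $u(0)\to0$ for $\delta=0$, whereas $u(0)\to F(\Phi_\lambda(\gamma))>F(\lambda/2)$ for $\delta=1$. For fixed $Q$ and $L$, the quantity $u(0)$ is a continuous function of $\delta\in[0,1]$, by \eqref{conv}. So for large $L$ we can choose $\delta\in[0,1]$ such that $u(0)=F(\lambda/2)$. Extract a convergent subsequence along which these $\delta$ converge. Its slope is $\lambda/2$ by \eqref{uF}. This makes the right-hand side of \eqref{key} negative, a contradiction. Hence $\alpha=\lambda=\Phi_\lambda(0)$.

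Thus, for every fixed $\delta\ge0$, all convergent subsequences have slope $\Phi_\lambda(\gamma\delta)$. Proposition \ref{prop:ident} gives, along the whole sequence and for all $\delta_j\ge0$,
\begin{equation}\label{final}
\E\Big[\one_E\,e^{-\sum_j\delta_jm_{y_j}(A_j)/\gamma}\Big]\longrightarrow\E\Big[\one_E\,e^{-\sum_j\Phi_\lambda(\delta_j)e^{\gamma y_j}M'(A_j)}\Big].
\end{equation}
With $y_j=0$ and the first item of Proposition \ref{prop:landau}, this is the second statement of the theorem. Corollary \ref{cor:surv} is the case of one cube and $\delta_1=0$.

\medskip
\noindent\emph{The case $b=+\infty$.} Fix $b'\in\R$ and put $L'=\pi/\omega+b'$. Then $L'\to\infty$, and eventually $L'\le L$. The time $T$ increases with $L$, so $N_{Q,L'}(A)=\infty$ implies $N_{Q,L}(A)=\infty$. By Corollary \ref{cor:surv},
\[
\limsup\P(N_{Q,L}(A)<\infty)\le\E\exp\big(-e^{\gamma(b'+c_*)}M'(A)\big).
\]
Since $M'(A)>0$ almost surely, the right-hand side tends to $0$ as $b'\to\infty$.\qed

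\section{Proofs of Sections \ref{sec:landau} and \ref{sec:touch}}

\noindent\emph{Proof of Proposition \ref{prop:landau}.}
1. Let $Z$ be the L\'evy process without negative jumps such that $\E[e^{-\tau Z_t}]=e^{t\tau\ln(\tau/\lambda)}$. Its density at time $t$ is $q_t(x)=t^{-1}\ell(x/t-\ln(\lambda t))$. We use two facts from \cite[Chapter VII, Theorem 1 and Corollary 3]{Bertoin}. The first passage times of $Z$ at the levels $-x$, $x\ge0$, form a killed subordinator with Laplace exponent $\Phi_\lambda$. Moreover, the passage time at $-x$ has density $xq_t(-x)/t$.

This subordinator has killing rate $\Phi_\lambda(0)=\lambda$. It has no drift, since $\Phi_\lambda(\delta)=o(\delta)$ at infinity. Dividing the density by $x$ and letting $x\to0$ shows that its L\'evy measure is $q_t(0)\,dt/t$. Hence $\Phi_\lambda(\delta)=\int(1-e^{-\delta\eta})\,\nu_\lambda(d\eta)$, and the formula is the exponential formula for Poisson processes. The statement on the mean follows from $\Phi_\lambda'(0)=1$.

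2. These are the classical asymptotics \cite{Zol}, as $x\to+\infty$:
\[
\ell(x)\sim x^{-2},\qquad\ell(-x)\sim(2\pi)^{-1/2}\exp\big(\tfrac12(x-1)-e^{x-1}\big).
\]

3. Put $m=M'(B(0,r))$ and $V=\M^{\rm f}_\lambda(B(0,r))$. By \cite{DRSV2}, $\E[m^p]\asymp r^{2dp-dp^2}$ for $0<p<1$. Jensen's inequality gives $\E[V^q|\F]\le m^q$, whence the upper bound. For the lower bound take $q<p<p'<1$. We have $\Phi_\lambda(\delta)-\lambda\ge c\,\delta^{q/p}$ for $\delta\ge1$. Apply the inequality $(\delta V)^q\ge1-e^{-\delta V}$ with $\delta=(m\wedge1)^{-p/q}$. This gives $\E[V^q|\F]\ge c\,(m\wedge1)^p\ge c\,(m^p-m^{p'})$. Since $\E[m^{p'}]=o(\E[m^p])$, it remains to let $p\downarrow q$.

4. Write $\Phi_\lambda(\Lambda^2\delta)=\Lambda v$. Equation \eqref{Phi} becomes $v\ln v=\Lambda(\delta-v)$. So $v\to\delta$, and $\Lambda\delta-\Phi_\lambda(\Lambda^2\delta)=v\ln v\to\delta\ln\delta$.\qed

\medskip
\noindent\emph{Proof of Theorem \ref{th:touch}.}
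For $s>0$ write $\E[e^{-s\,\mathrm{load}}]=e^{-t(s)}$, with $t(s)\in(0,\infty)$. The recursive construction gives $t=s+g\,\E[1-e^{-tn_0}]$, that is,
\[
s=\psi(t(s)),\qquad\psi(t)=t\,(1-gH(t)).
\]
The function $\psi$ is convex and vanishes at $0$, so $t(s)$ is the unique positive solution. Let $g=1/H(\lambda/n)$. For $\tau>0$,
\[
a_n\psi(\tau/n)=\tau\,\frac{H(\lambda/n)-H(\tau/n)}{\chi(n)}=\tau\int_0^\infty\frac{e^{-\lambda x}-e^{-\tau x}}{x}\,\frac{\chi(nx)}{\chi(n)}\,dx\longrightarrow\tau\ln\frac\tau\lambda,
\]
by Potter's bounds and Frullani's formula. Hence $n\,t(\delta/a_n)\to\Phi_\lambda(\delta)$ for $\delta>0$, and the convergence is locally uniform by monotonicity. The loads of the $n$ edges are independent, so
\[
\E\Big[\exp\Big(-\frac1{a_n}\int f\,dV_n\Big)\Big]=\E\Big[\exp\Big(-\int n\,t(f/a_n)\,d\mu_n\Big)\Big].
\]
The first claim follows from $\mu_n\to\mu$.

If $g=g_c$, then $\psi(t)=g_ct\,(H(0)-H(t))$. By Karamata's theorem, $H(0)-H(t)\sim\int_{1/t}^\infty\chi(x)\,dx/x$ is slowly varying as $t\to0$. With $a_n'=1/\psi(1/n)$ we get $a_n'\psi(\tau/n)\to\tau$. The same argument now gives the limit $\E[\exp(-\int f\,d\mu)]$.\qed

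\section{Proof for free fields}

\noindent\emph{Proof of Theorem \ref{th:gen}.}
Let $b\in\R$. Fix cubes $A_j$, numbers $\delta_j\ge0$, an event $E$ and $\varepsilon>0$. Subdividing the cubes changes neither side of \eqref{stable}. After a fine enough subdivision, we can find a time $t_0$, finitely many disjoint events $E_i$ of total probability at least $1-\varepsilon$, and constants $y_{ij}$, such that on $E_i$
\[
|G_t(x)-y_{ij}|\le\varepsilon\qquad\text{for all }t\ge t_0,\ x\in A_j .
\]
With probability tending to one, none of the fields $\widetilde X$ and $y_{ij}\pm\varepsilon+X$ is stopped before time $t_0$ anywhere on $\bigcup A_j$. In that case, on $E_i$,
\[
m_{y_{ij}-\varepsilon}(A_j)\le N_{Q,L}(A_j)\le m_{y_{ij}+\varepsilon}(A_j).
\]
Apply \eqref{final} on each event $E\cap E_i$ and sum over $i$. The lower and upper limits of $\E[\one_Ee^{-\sum_j\delta_jN_{Q,L}(A_j)/\gamma}]$ then lie, up to an error $\varepsilon$, between the two numbers
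\[
\E\Big[\one_E\exp\Big(-e^{\pm2\gamma\varepsilon}\sum_j\Phi_\lambda(\delta_j)\widetilde M'(A_j)\Big)\Big].
\]
Letting $\varepsilon\to0$ settles the case $b\in\R$. For $b=-\infty$ the argument is the same, using Proposition \ref{prop:ident} with the parameters $\sigma\delta_j$, whose slopes are $\delta_j$. The case $b=+\infty$ follows from the case $b\in\R$ by monotonicity in $L$, as before.\qed

\end{document}
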